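\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\Reff}{R_{\mathrm{eff}}}
\newcommand{\Ceff}{C_{\mathrm{eff}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\lr}{\leftrightarrow}

\title{A diffusion on the stable carpet via duality of resistances}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider critical Boltzmann planar maps with large faces, in the whole range of exponents where their scaling limit is the stable carpet. We prove that the random walk is tight when time is rescaled by the product of the volume and a median resistance, and that every subsequential limit is a reversible and mixing Markov process with continuous paths on the carpet. The main step is a Russo--Seymour--Welsh theorem: all the resistances between macroscopic boundary arcs of a Boltzmann disk have the same deterministic order of magnitude. It is obtained by peeling along random walks on the dual map, and uses neither self-duality nor Liouville quantum gravity.
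\end{abstract}

\section*{Introduction}

\paragraph{Random planar maps with large faces.}
Give each finite rooted bipartite planar map the weight $w(m)=\prod_f q_{\deg(f)/2}$, where the product runs over the faces. Suppose that $\mathbf q=(q_k)$ is admissible and critical, and that
\[ q_k\sim c_0\, c_{\mathbf q}^{-k}\,k^{-a} \]
for some $a\in(3/2,5/2)$. Le Gall and Miermont \cite{LGM} showed that such maps keep macroscopic faces, and so leave the universality class of the Brownian sphere. Curien, Miermont and Riera \cite{CMR} recently proved that they have a scaling limit. For $a\in[2,5/2)$ the limit is called the \emph{stable carpet}, and it is almost surely homeomorphic to the Sierpi\'nski carpet. We always assume that $a$ is in this range.

\paragraph{The random walk on random planar maps.}
For several models with small faces, the connection with Liouville quantum gravity has given the exponents of the walk \cite{GM,GH}. For tree-weighted and FK--Ising maps, recent preprints also give its scaling limit \cite{H,OA}. Much less is available with large faces. The local limit is recurrent \cite{BS}, and Curien and Marzouk \cite{CM} proved that the walk is subdiffusive, with exponent at most $1/3$. As far as we know, the literature contains no scaling limit for the walk in the carpet phase, even along subsequences, and no proof that resistances have a deterministic order of magnitude.

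Carpets are difficult because they have no local cut points. Such points do exist in planar percolation clusters, where the scaling limit of the walk was obtained in \cite{DMMY}. On the standard Sierpi\'nski carpet, Barlow and Bass \cite{BB89,BB90} built a diffusion as a subsequential limit by using reflection symmetries. A random map has no such symmetry.

\paragraph{The model and its time scale.}
Let $M_n$ be sampled from $w$ conditioned to have between $n$ and $2n$ vertices. Let $d_n$ be its graph distance multiplied by $n^{-1/(2a-1)}$, and let $\mu_n$ be the uniform probability measure on its vertices. By \cite{CMR}, the space $(V(M_n),d_n,\mu_n)$ converges in distribution, for the Gromov--Hausdorff--Prokhorov topology, to a space $(\mathcal S,d,\mu)$. This is the stable carpet, with distances multiplied by an independent factor which accounts for the random size. The measure $\mu$ has full support.

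Let $D_l$ be a Boltzmann map with a boundary of length $2l$, and let $R_l$ be a median of the effective resistance in $D_l$ between two opposite quarters of the boundary. The largest faces of $M_n$ have degree of order
\[ \ell=\lfloor n^{1/(a-1/2)}\rfloor . \]
Consider the continuous-time random walk on $M_n$ which starts from $\mu_n$ and crosses each incident edge at rate $1$. We write $Z^n_t$ for its position at time $t\,nR_\ell$, and $\mathbf P_n$ for the law of $Z^n$ given $M_n$.

\begin{theorem}\label{thm_main}
Let $a\in[2,5/2)$. Every sequence of integers tending to infinity has a subsequence along which
\[ \bigl(V(M_n),d_n,\mu_n,\mathbf P_n\bigr)\xrightarrow{\ (d)\ }(\mathcal S,d,\mu,\mathbf P). \]
Almost surely, $\mathbf P$ is the law of a stationary and reversible Markov process $Z$ on $\mathcal S$, with marginal $\mu$ and continuous paths. This process is mixing: $\mathbf E[f(Z_0)g(Z_t)]\to\mu(f)\mu(g)$ as $t\to\infty$, for all $f,g\in L^2(\mu)$.
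\end{theorem}

The convergence means that the spaces can be coupled and isometrically embedded in a common Polish space so that, almost surely, the sets converge for the Hausdorff distance, and the measures $\mu_n$ and $\mathbf P_n$ converge weakly (with the Skorokhod topology on paths). Continuity and mixing together show that $nR_\ell$ is the correct time scale up to constants. We do not prove that the limit is unique, and we do not compute $R_l$.

\paragraph{Crossing resistances.}
Theorem \ref{thm_main} rests on the following estimate. The resistance between two boundary arcs is the resistance between their sets of vertices.

\begin{theorem}\label{thm_rsw}
For all $\delta,\eps>0$, there is $K$ such that the following holds for $l$ large enough. If the boundary of $D_l$ is split into four consecutive arcs $I,L,J,L'$, each of length at least $\delta l$, then
\[ \P\bigl(K^{-1}R_l\le \Reff(L\lr L')\le KR_l\bigr)\ge 1-\eps . \]
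\end{theorem}

Our starting point is the work of Budzinski and Leh\'ericy \cite{BL}. They combine duality of resistances with peeling to bound resistances from below in the uniform infinite half-plane map, and they point to two-sided tightness of crossing resistances as the natural next step. Their argument needs the model to be self-dual. Maps with large faces are very different from their duals, so the order of magnitude $R_l$ is not known in advance.

\paragraph{Ingredients of the proofs.}
There are three main ideas.
\begin{itemize}
\item The first is that the range of a family of random walks can be wired at little cost (Lemma \ref{lem_wire}). We peel along such walks on the dual map, as Benjamini and Curien did with a single walk \cite{BeC}. The unexplored region is a fresh Boltzmann disk, so it has a chance to conduct well, and therefore the walks cannot stall. This gives Theorem \ref{thm_rsw}.
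\item The second is to apply Theorem \ref{thm_rsw} inside the holes of suitable explorations. This shows that functions of bounded energy form a compact family and separate points.
\item The third is needed for continuity. A limit of local Dirichlet forms may be non-local \cite{Mo}: the walk could travel instantly along a thin, insulated wire. We exclude this by counting the small holes that such a wire would cut out.
\end{itemize}
We need no lower bound on the growth of $R_l$ beyond a crude polynomial one. In particular, we do not go through convergence of resistance metrics as in \cite{Cr}.

\paragraph{An analogy with percolation.}
As in Russo--Seymour--Welsh theory, Theorem \ref{thm_rsw} transfers information from one shape of domain to all the others. Results of this kind were proved for resistances in the exponential of the Gaussian free field by Biskup, Ding and Goswami \cite{BDGo}, and for approximations of the chemical distance in conformal loop ensemble carpets by Miller \cite{Mi}. The passage from resistance estimates to a process, through Poincar\'e inequalities and cutoff functions, is in the spirit of Kusuoka and Zhou \cite{KZ}.

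\paragraph{Structure of the paper.}
Section \ref{sec_def} collects definitions and known estimates. Theorem \ref{thm_rsw} is proved in Section \ref{sec_rsw}. Section \ref{sec_reg} deals with the regularity of functions of bounded energy, Section \ref{sec_cut} with cutoff functions, and Section \ref{sec_wall} with thin wires. These results are combined in Section \ref{sec_proof} to prove Theorem \ref{thm_main}. Section \ref{sec_persp} lists some open questions.

\section{Definitions and basic estimates}\label{sec_def}

We write $\alpha=a-1\in[1,3/2)$ and $\beta=a-1/2\in[3/2,2)$. The constants $c,C$, and those hidden in $\asymp$, depend only on $\mathbf q$ unless indicated. We omit integer parts.

\subsection{Boltzmann disks and their duals}

\paragraph{Disks.}
Let $W^{(l)}$ be the total weight of the maps whose root face, called the external face, has degree $2l$. The external face carries no weight, and its boundary need not be simple. We have (see \cite{BC,BCM,Cu})
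\[ \widehat W(l):=c_{\mathbf q}^{-l}\,W^{(l)}\asymp(1+l)^{-a}. \]
The \emph{Boltzmann disk} $D_l$ follows the normalized law $\P_l$, which is invariant under rotating the root along the boundary. Its boundary is a cyclic sequence of $2l$ \emph{sides} and $2l$ \emph{corners}, and an \emph{arc} is a set of consecutive sides. Cutting the map at a pinch point shows that two corners separated by $2j$ sides belong to the same vertex with probability
\begin{equation}\label{eq_pinch}
W^{(j)}W^{(l-j)}/W^{(l)}\asymp\min(j,l-j)^{-a}.
\end{equation}

For a function $f$ on the vertices of a map $D$, let $\En_D(f)$, or simply $\En(f)$, be the sum of $(f(x)-f(y))^2$ over the edges $xy$. If $s$ is a side, $f(s)$ is the mean of $f$ over its two endpoints. If $A$ is a set of sides, $\mathsf u_A$ is the uniform probability measure on $A$, and $f(A)$ is the average of $f(s)$ over $A$. The Dirichlet form of $Z^n$ on $L^2(\mu_n)$ is
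\[ \En_n(f)=\frac{n}{|V(M_n)|}\,R_\ell\,\En_{M_n}(f). \]

\paragraph{Duality.}
The dual network $D^\dagger$ has one vertex for each inner face of $D$, and one vertex of degree $1$, called a \emph{terminal}, for each side of the boundary. Its edges are dual to those of $D$. Let $\pi(s,t)$ be the probability that the simple random walk on $D^\dagger$, started from the terminal $s$, makes its next visit to a terminal at $t$.

\begin{lemma}\label{lem_dual}
\begin{enumerate}
\item If the boundary of $D$ is split into four consecutive arcs $I,L,J,L'$, then $\Reff^{D}(L\lr L')=\Ceff^{D^\dagger}(I\lr J)$, where $\Ceff$ denotes effective conductance.
\item Let $\sigma$ be a signed measure of total mass $0$ on the sides. Let $\sigma[s,t]$ be the mass of the arc from $s$ to $t$, the two extreme sides counting for one half. Then, for every $f$,
\[ \sigma(f)^2\le \En_D(f)\sum_{s,t}\pi(s,t)\,\sigma[s,t]^2 . \]
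\end{enumerate}
\end{lemma}

\begin{proof}
The first item is the classical duality used in \cite{BL}. For the second, choose $g$ on the terminals with $g(t)-g(s)=\sigma[s,t]$, and extend it harmonically to $D^\dagger$. Its energy is half of the sum on the right. Turning its gradient by a right angle gives a flow on $D$ with the same energy. The divergence of this flow is $\sigma$, the mass of each side being shared between its endpoints. We conclude by the Cauchy--Schwarz inequality.
\end{proof}

\subsection{Peeling}\label{subsec_peel}

\paragraph{Explorations.}
We use the peeling process of Budd \cite{Bu}, and refer to \cite{Cu} for the facts recalled here. An exploration of $D_l$ starts from the external face alone, with one \emph{hole} bounded by its $2l$ sides. The boundary of the current hole is the \emph{frontier}. At each step, one side of the frontier is glued either to a new face or to another side of the frontier, which creates a \emph{peeled edge}. In the second case, the hole splits in two. One part is \emph{swallowed}, meaning that the map filling it is revealed, and the exploration continues in the other. By default, the hole with the smaller perimeter is swallowed. A side which has left the frontier is \emph{consumed}.

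We identify a hole with the map that fills it, a hole of perimeter $0$ being a single vertex. Each vertex of $D_l$ then belongs to exactly one hole, current or swallowed. Each edge is either peeled or belongs to exactly one hole.

The side to peel may depend on the revealed part and on independent randomness. The \emph{spatial Markov property} says that, at any stopping time, the current hole is conditionally a Boltzmann disk. Likewise, a hole is an independent Boltzmann disk at the moment it is swallowed.

\paragraph{The reference law.}
Let $X_j$ be the variation of the half-perimeter of the frontier during the first $j$ steps. Under the half-plane law $\P_\infty$, the frontier is infinite and the increments of $X$ are i.i.d. with a law $\nu$. An increment $k\ge0$ reveals a face of degree $2k+2$. An increment $-k<0$ swallows a hole of perimeter $2k-2$, on the left or on the right with equal probabilities. We have $\nu(-k)>0$ for all $k\ge1$, and $\nu(\pm k)\sim c_\pm k^{-a}$, with $c_+=c_-$ if $a=2$. Moreover, $j^{-1/\alpha}X_j$ converges to a stable law without centering \cite{BC,BCM}, so that $|\sum_{|k|\le m}k\nu(k)|\le Cm^{1-\alpha}$.

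Under $\P_l$, a possible sequence of $j$ steps has probability
\begin{equation}\label{eq_density}
\frac{\widehat W(l+X_j)}{\widehat W(l)}\times\text{its probability under }\P_\infty .
\end{equation}
With the default rule, the factor is at most $C$ if $X_{j-1}\ge-l/2$. It is at least $c$ if $X_j\le l$.

Let $T_m=\min\{j:|X_j|\ge m\}$. For every stopping time $\tau$, we have
\begin{equation}\label{eq_exit}
\P_\infty(T_m\le\tau)\asymp m^{-\alpha}\,\E_\infty[\tau\wedge T_m].
\end{equation}
The lower bound comes from the increments smaller than $-2m$. For the upper bound, take a smooth $\varphi\ge0$ with $\varphi(0)=0$ and $\varphi=1$ outside $(-1,1)$, and note that $\varphi(X_j/m)$ has drift $O(m^{-\alpha})$. In particular, $\E_\infty T_m\asymp m^\alpha$. If an exploration is stopped no later than $T_m$ and its last increment is $\Delta$, we call $\xi=30m+4|\Delta|$ its \emph{reach}. Since $\P_\infty(|\Delta|\ge x)\le C(m/x)^\alpha$, we have
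\begin{equation}\label{eq_reach}
\E_\infty[\xi\wedge l]\le Cm\log(2+l/m).
\end{equation}

We borrow from \cite{BL} the \emph{local algorithm at scale $m$}: fix a side, called the anchor, and keep peeling the $5m$-th side on its right along the current frontier until time $T_m$. Before the last step, only the $7m$ original sides following the anchor can be consumed, and the frontier contains at most $10m$ new sides.

\paragraph{Pointed disks.}
Let $\P^\bullet_l$ be the Boltzmann law on disks with a marked vertex $y$. Its partition function is $c_{\mathbf q}^l\,h(l)$, where $h(l)=4^{-l}\binom{2l}{l}\asymp(1+l)^{-1/2}$, so $\E_l|V|\asymp l^\beta$. Under $\P_l^\bullet$ we always keep the hole containing $y$. It is a pointed Boltzmann disk at any stopping time. Its half-perimeter jumps from $k$ to $k'$ with probability $\nu(k'-k)h(k')/h(k)$, and is a martingale by criticality. It follows that
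\begin{equation}\label{eq_green}
\E_l^\bullet\bigl[\text{number of steps made with half-perimeter in }[k,2k)\bigr]\le Ck^\alpha .
\end{equation}
Indeed, each such step leads to a value at most $k/2$ with probability at least $ck^{-\alpha}$. From there, the martingale never returns to $[k,\infty)$ with probability at least $1/2$.

\subsection{Volumes and distances}

We use the bijection with labelled mobiles \cite{BDG}, see \cite{LGM,BM,Ma}. A pointed disk is encoded by $l$ independent mobiles, attached to the down-steps of a uniform $\pm1$ bridge of length $2l$. The labels are the distances to $y$ up to a shift. A mobile has $m$ labelled vertices with probability $\asymp m^{-1-1/\beta}$ for large $m$. In particular, $w(|V|=m)\asymp m^{-2-1/\beta}$.

If $x$ is a uniform vertex of $M_n$, then conditionally on the face degrees, the distance to $x$ evolves around each face as a uniform $\pm1$ bridge, up to rotation. Finally, the invariance principle for the mobiles shows that the following variables are tight:
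\[ |E(M_n)|/n,\qquad \ell^{-2}\sum_f\deg(f)^2,\qquad \ell\big/\max_f\deg(f). \]

\begin{lemma}\label{lem_vol}
We have $\P_l^\bullet(|V|\ge\lambda l^\beta)\le C\lambda^{-1/\beta}$ and $\P_l(|V|\le m)\le C\exp(-c\,l\,m^{-1/\beta})$.
\end{lemma}

\begin{proof}
Under $\P_l^\bullet$, the variable $|V|-1$ is the sum of the sizes of the $l$ mobiles. This gives the first bound, as well as $\P^\bullet_l(|V|\le m)\le\exp(-clm^{-1/\beta})$. The law $\P_l$ has density at most $Cl^\beta/|V|$ with respect to $\P_l^\bullet$, and we sum over the dyadic ranges of $|V|$.
\end{proof}

\begin{lemma}\label{lem_deep}
For every $\eps>0$, there is $\rho>0$ such that, for $l$ large enough, $y$ is at distance more than $\rho\sqrt l$ from the boundary with $\P_l^\bullet$-probability at least $1-\eps$.
\end{lemma}

\begin{proof}
A mobile has size at least $x^{2\beta}$ with probability of order $x^{-2}$. By \cite{LGM}, it then has a label lower than that of its root by more than $x$, with probability bounded from below. Let $b_1,\dots,b_l$ be the labels of the roots minus their minimum. Given the bridge, the event of the lemma fails with probability at most $\exp\bigl(-c\sum_i(b_i+\rho\sqrt l)^{-2}\bigr)$. The sum converges in law to $\int_0^1(\sqrt2\,\mathbf e_t+\rho)^{-2}dt$, where $\mathbf e$ is a Brownian excursion. This integral tends a.s. to infinity as $\rho\to0$.
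\end{proof}

\begin{lemma}\label{lem_faces}
Let $x$ be a uniform vertex of $M_n$. For every $\eps>0$, there is $\delta>0$ such that, for $n$ large enough and with probability at least $1-\eps$, the function $d_n(x,\cdot)$ varies by less than $\eps$ along any $\delta\ell$ consecutive sides of any face. Moreover, the inverse of the $d_n$-diameter of a largest face is tight.
\end{lemma}

\begin{proof}
Take a face of degree $k$ and let $j=\min(k,\delta\ell)$. Cover it by $Ck/j$ windows of length $2j$, and use the sixth moment of the maximum of the bridge in each. The first claim fails for this face with probability at most $Ckj^2\eps^{-6}\ell^{-3}\le C\eps^{-6}\delta k^2/\ell^2$, and we sum over the faces. The second claim holds because a bridge of length $k$ has fluctuations of order $\sqrt k$.
\end{proof}

\section{Crossing resistances}\label{sec_rsw}

This section proves Theorem \ref{thm_rsw}. It is convenient to start from another definition of $R_l$. We fix $p=9/10$. For an arc $I$ of $\partial D_l$, we set
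\[ \Gamma(I,d)=\sum_{s\in I}\ \sum_{t:\ \mathrm{dist}(t,I)\ge d}\pi(s,t), \]
where distances are measured along the boundary. If $I$ has $r$ sides, let $\Gamma^-(I)$ be the same sum taken over the sides $t$ on the left of $I$ at distance between $10r$ and $20r$. When $r$ is a power of $10$, we define
\[ R_r=\sup_{l\ge r}\ \E_l\bigl[\Gamma(I,10r)^p\bigr]^{1/p},\qquad |I|=r, \]
and we let $R$ be constant on each interval $[10^j,10^{j+1})$. We will prove Theorem \ref{thm_rsw} for this sequence. The theorem then shows that it is comparable to the median of the Introduction for large $l$, so we keep the new definition from now on.

The proof is based on the next two results. The first one says that $R_r$ does not depend much on the choices made in its definition.

\begin{proposition}\label{prop_R}
If $r\le r'$ are powers of $10$, then
\begin{equation}\label{eq_doubling}
0<c\,(r/r')^{1/2}R_r^p\le R_{r'}^p\le (r'/r)\,R_r^p .
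\end{equation}
Moreover, if $|I|=r$ and $l\ge100r$, then $\E_l[\Gamma^-(I)^p]\ge cR_r^p$.
\end{proposition}

In particular, $R_r\le C(l/r)^{5/9}R_l$ for all $r\le l$. The second result holds in any finite network with unit conductances.

\begin{lemma}\label{lem_wire}
Let $I$ and $B$ be disjoint sets of vertices. Along each edge leaving $I$, launch an independent Poisson number, with mean $t$, of simple random walks, and stop them when they return to $I$. Let $\mathcal R$ be the union of $I$ and of their ranges. Then, for every $x>0$,
\[ \P\bigl(\mathcal R\cap B=\emptyset,\ \Ceff(\mathcal R\lr B)\ge x\bigr)\le\frac{2}{tx}. \]
Consequently, $\E[\Ceff(\mathcal R\lr B)^p;\ \mathcal R\cap B=\emptyset]\le Ct^{-p}$.
\end{lemma}

\begin{proof}
Let $b=\Ceff(I\lr B)$. The number of walks that hit $B$ is Poisson with mean $tb$. If $x<2b$, the probability is thus at most $e^{-tx/2}\le2/(tx)$.

Assume now that $x\ge2b$. Let $\psi(z)$ be the probability of hitting $I$ before $B$ from $z$, and let $m=\min_{\mathcal R}\psi$. The function $\min(1,\psi/m)$ has energy at most $b/m$. Hence, on our event, some walk visits the set $\{\psi\le b/x\}$, and no walk hits $B$. A walk which visits this set goes on to avoid $B$ with probability at most $b/x\le1/2$. The mean number of walks that visit the set and avoid $B$ is therefore at most $2tb^2/x$. This number is independent of the number of walks that hit $B$. Our probability is at most $2tb^2e^{-tb}/x\le2/(tx)$.
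\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_R}]
The last inequality in \eqref{eq_doubling} follows by cutting an arc of length $r'$ into arcs of length $r$, since $x\mapsto x^p$ is subadditive.

For the rest, we define a \emph{test} of an arc $I$ of length $r$ with intensity $t$. From each terminal of $I$, launch a Poisson number, with mean $t$, of walks on the dual, each one ending at its next visit to a terminal. Follow them one after the other, in a uniformly random order, and peel a side of the frontier whenever a walk wants to cross it. The test stops when all the walks have ended, or when $|X|\ge r$, or when a side at distance at least $r$ from $I$ has been consumed. Let $g(r,t)$ be its expected number of steps under $\P_\infty$, and let
\[ G_r=r^{-\alpha}\int_0^\infty g(r,t)\,t^{-1-p}\,dt . \]
Since $0<g(r,t)\le Cr^\alpha\min(1,tr)$, we have $0<G_r<\infty$. We will use the fact that $\int_0^\infty(1-e^{-tx})t^{-1-p}dt$ is a constant multiple of $x^p$.

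\emph{Peeling steps produce long jumps.} We claim that if $|I'|=r'\ge r$ and $l\ge100r'$, then
\begin{equation}\label{eq_lowerG}
\E_l[\Gamma^-(I')^p]\ge c\,(r/r')^{1/2}G_r .
\end{equation}
Work first under $\P_\infty$. Test sub-arcs of $I'$ of length $r$ from left to right. Each one starts $10r$ sides to the right of the previous one and of everything consumed so far, so the numbers of steps of these tests all have conditional mean $g(r,t)$. Stop after
\[ N=\max\Bigl(1,\frac{c\,r'}{r\log(2+r'/r)}\Bigr) \]
tests, or as soon as the sum of their reaches exceeds $r'/2$. If $c$ is small, then by \eqref{eq_reach} each of the $N$ tests is performed with probability at least $1/2$.

At each step, the sides at distance between $10r'$ and $20r'$ on the left of $I'$ are within $25r'$ of the peeled side along the frontier. So with probability at least $c\,r'^{-\alpha}$, the peeled side is glued to one of them. This ends the current walk there, and stops the procedure. By \eqref{eq_density}, the same lower bound holds for these sequences of steps under $\P_l$, and therefore
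\[ \E_l\bigl[1-e^{-t\Gamma^-(I')}\bigr]\ge c\,N\,r'^{-\alpha}g(r,t). \]
Integrating against $t^{-1-p}dt$ gives \eqref{eq_lowerG}, because $\alpha-1<1/2$.

\emph{Long jumps require peeling steps.} Let $|I|=r\ge10$, and write $\Gamma_1=\Gamma(I,r)$ and $\Gamma_2=\Gamma(I,10r)$. We may assume that $l\ge10r$, since otherwise $\Gamma_2=0$. Consider the first walk of the test which ends at distance at least $r$ from $I$. Given the map, it exists and ends at distance at least $10r$ with probability $(1-e^{-t\Gamma_1})\Gamma_2/\Gamma_1$. In that case the test is stopped by $|X|\ge r$. Indeed, if a side at distance at least $r$ is first consumed while $|X|<r$, then the current walk ends at distance between $r$ and $5r$. By \eqref{eq_density} and \eqref{eq_exit}, we get
\[ \E_l\bigl[(1-e^{-t\Gamma_1})\Gamma_2/\Gamma_1\bigr]\le Cr^{-\alpha}g(r,t),
\qquad\text{hence}\qquad \E_l\bigl[\Gamma_1^{p-1}\Gamma_2\bigr]\le CG_r . \]
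We also have $\E_l[\Gamma_1^p]\le10R_{r/10}^p$ by subadditivity. H\"older's inequality now yields
\[ R_r^p\le C\,G_r^{\,p}\,\bigl(R_{r/10}^p\bigr)^{1-p}. \]
Let $x_r=R_r^p/G_r$. Since $G_{r/10}\le CR_r^p$ by \eqref{eq_lowerG}, this gives $x_r^p\le Cx_{r/10}^{1-p}$. As $1-p<p$, the sequence $x_r$ is bounded. We may therefore replace $G_r$ by $R_r^p$ in \eqref{eq_lowerG}, which proves both remaining claims.
\end{proof}

We now turn Proposition \ref{prop_R} into Poincar\'e inequalities on the boundary. For $\delta\in(0,1]$, let $\Xi_\delta(D)$ be the supremum of $\sigma(f)^2/\En_D(f)$ over all $f$ and all $\sigma$ of total mass $0$ such that $|\sigma|\le\mathsf u_{\partial D}$ and $|\sigma(I)|\le\delta$ for every arc $I$. For an arc $A$, let $\Xi^A(D)$ be the same supremum under the sole constraints $|\sigma|\le \mathsf u_A+\mathsf u_{\partial D}$ and total mass $0$.

\begin{lemma}\label{lem_flow}
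We have $\E_l[\Xi_\delta^p]\le C\delta^{3/10}R_l^p$. If $|A|\ge\delta l$, then $\E_l[(\Xi^A)^p]\le C\delta^{-1/2}R_l^p$.
\end{lemma}

\begin{proof}
For each power of ten $r\le l$, cut the boundary into arcs $I$ of length $r$ (one may be shorter). Let $m(I)$ be a deterministic bound for $|\sigma(I')|$, valid for all allowed $\sigma$ and all arcs $I'$ within distance $110r$ of $I$. In Lemma \ref{lem_dual}, the pairs $(s,t)$ at distance in $[11r,110r)$ contribute at most $\sum_I\Gamma(I,10r)\,m(I)^2$. The pairs at distance at most $10$ contribute at most $\sum_{|I|=1}m(I)^2$. By subadditivity and \eqref{eq_doubling}, the $p$-th moment of the supremum is at most
\[ CR_l^p\sum_r(l/r)^{1/2}\sum_{|I|=r}m(I)^{9/5}. \]
For $\Xi_\delta$, the inner sum is at most $C(l/r)\min(r/l,\delta)^{9/5}$. For $\Xi^A$, it is at most $C\min(1,r/(\delta l))^{4/5}$. Summing over $r$ gives the result.
\end{proof}

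\begin{proof}[Proof of Theorem \ref{thm_rsw}]
Taking $\sigma$ proportional to $\mathsf u_L-\mathsf u_{L'}$ shows that $\Reff(L\lr L')\le4\delta^{-2}\Xi_1$. So the upper bound follows from Lemma \ref{lem_flow}.

For the lower bound, say that $L$ is on the left of $I$. We launch on $D_l^\dagger$ the walks of Lemma \ref{lem_wire} from the set $I$. Note that they now bounce back from the other terminals. Let $E$ be the event that no walk visits $J$. By Lemma \ref{lem_dual},
\[ \P(E)=\E\bigl[\exp(-t\Reff(L\lr L'))\bigr]. \]
It is therefore enough to make $\P(E)$ small with $t=K/R_l$.

We peel along the walks, always keeping the hole adjacent to $J$, and we stop if $J$ is hit. On $E$, the boundary of the final hole $H$ consists of $J$, a part of $L$, a part of $L'$, and an arc $\Lambda$. The sides of $\Lambda$ belong to $I$ or to visited faces, while the terminals of the three other parts are unvisited. Given the exploration, $H$ is a Boltzmann disk. We fix a power of ten $r\le\delta l/200$ and distinguish two cases.

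\emph{The arc $\Lambda$ is long.} Cut $L\cup J$ into deterministic arcs $B$ of length $r$. On $E\cap\{|\Lambda|\ge r\}$, let $I'$ consist of the $r$ leftmost sides of $\Lambda$. The quantity $\Gamma^-(I')$, computed in $H$, is at most the sum of $\Ceff(\mathcal R\lr B)$ over the unvisited arcs $B$. By Proposition \ref{prop_R} and Lemma \ref{lem_wire},
\[ cR_r^p\,\P(E,\ |\Lambda|\ge r)\le\sum_B\E\bigl[\Ceff(\mathcal R\lr B)^p;\ \mathcal R\cap B=\emptyset\bigr]\le C\,\frac lr\,t^{-p}. \]

\emph{The arc $\Lambda$ is short.} Extend each of $L$ and $L'$ by the adjacent third of $J$. Let $\Pi$ be the number of pairs of corners, one in each extended arc, which belong to the same vertex. By \eqref{eq_pinch}, we have $\E\Pi\le C(\delta)\,l^{2-a}$. On $E\cap\{|\Lambda|<r\}$, we can apply \eqref{eq_pinch} in $H$, so the conditional expectation of $\Pi$ is at least
\[ c\sum_{i,j\le\delta l/3}(i+j+r)^{-a}\ge c\,l^{2-a}\log(\delta l/r). \]

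Altogether, we have
\[ \P(E)\le\frac{C(\delta)}{\log(\delta l/r)}+C\,\frac lr\,(tR_r)^{-p}. \]
We take $r$ comparable to a small multiple of $l$, and then $K$ large, using \eqref{eq_doubling}.
\end{proof}

\section{Functions of bounded energy}\label{sec_reg}

Our next goal is to show that a function of energy $O(1/R_l)$ is continuous at macroscopic scales, except on a set of small volume.

\begin{proposition}\label{prop_reg}
For every $\eps>0$, there are $K,\rho>0$ such that, for $l$ large enough, the following holds with $\P_l$-probability at least $1-\eps$. For every function $f$, there is a set $G$, containing all but at most $\eps l^\beta$ vertices, such that for $y,y'\in G$:
\begin{enumerate}
\item $|f(y)-f(\partial D_l)|^2\le KR_l\,\En(f)$;
\item $|f(y)-f(y')|^2\le\eps R_l\,\En(f)$ if $y$ and $y'$ are at distance at most $\rho\sqrt l$.
\end{enumerate}
\end{proposition}

The idea is to compare the averages of $f$ on the boundaries of a nested sequence of holes around $y$. There is room to spare, because volumes decrease like $k^\beta$ with the perimeter $k$, whereas resistances increase at most like $k^{-5/9}$.

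\begin{proof}
Fix $\eta>0$ small, and set $\eta_k=\eta\min(1,k/l)^{1/100}$. We explore a pointed disk in \emph{rounds}. A round which starts from a hole of half-perimeter $k$ runs the local algorithm at scale $\eta_kk/100$, with an anchor chosen by a deterministic rule. Let $H_0=D_l,H_1,H_2,\dots$ be the holes containing $y$ at the end of the successive rounds, and let $k_i$ be their half-perimeters. We stop as soon as $k_i\le l^{1/10}$. Given $\delta>0$, let $H^*$ be the first $H_i$ with $k_i\le\delta l$. We call $y$ \emph{fine} if the following properties hold.
\begin{enumerate}
\item[(i)] We have $k_i\le l/\eta$ for all $i$, and $k_i\le\delta l/\eta$ from $H^*$ on.
\item[(ii)] We have $\eta_{k_i}\le k_{i+1}/k_i\le\eta_{k_i}^{-1}$ for all $i$.
\item[(iii)] For each power of two $k$, at most $\eta_k^{-2}$ of the $k_i$ lie in $[k,2k)$.
\item[(iv)] We have $|V(H_i)|\le\eta_{k_i}^{-4}k_i^\beta$ and $\Xi_1(H_i)\le\eta_{k_i}^{-7}R_{k_i}$ for all $i$.
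\item[(v)] The hole $H^*$ contains all the vertices at distance at most $\rho\sqrt l$ from $y$.
\end{enumerate}

\emph{Most vertices are fine.} Property (i) fails with probability at most $2\eta$, because the half-perimeter is a martingale. Now fix a dyadic scale $k$. A step at this scale violates (ii) with probability at most $C\eta_k^{1/2}k^{-\alpha}$, so by \eqref{eq_green} some step does with probability at most $C\eta_k^{1/2}$. By \eqref{eq_exit} and absolute continuity, a round at this scale has at least $c(\eta_kk)^\alpha$ steps on average. Hence the expected number of such rounds is at most $C\eta_k^{-3/2}$, and (iii) fails with probability at most $C\eta_k^{1/2}$.

For a given hole, the volume bound in (iv) fails with probability at most $C\eta_k^2$ by Lemma \ref{lem_vol}. When it holds, the pointed law has density at most $C\eta_k^{-4}$ with respect to the unpointed one. By Lemma \ref{lem_flow}, the second bound then fails with probability at most $C\eta_k^{7p-4}\le C\eta_k^2$. Summing over the rounds and the scales, (i)--(iv) hold with probability at least $1-C\eta^{1/3}$. Under (ii), the half-perimeter of $H^*$ is at least $c(\eta,\delta)\,l$. So by Lemma \ref{lem_deep}, we can choose $\rho=\rho(\eta,\delta)$ such that $y$ is fine with probability at least $1-C\eta^{1/3}$. Under $\P_l$, the expected number of vertices that are not fine is thus at most $C\eta^{1/3}l^\beta$.

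\emph{A maximal inequality.} Let
\[ f^*(y)=\max_i\frac{l^\beta\,\En_{H_i}(f)}{|V(H_i)|}. \]
The explorations towards two vertices coincide until they separate them. So the holes $H_i$ associated with all possible $y$ are pairwise nested or disjoint. By considering the maximal ones for which the ratio exceeds $2\En(f)/\eps$, we see that $f^*\le2\En(f)/\eps$ outside a set of at most $\eps l^\beta/2$ vertices. Let $G$ be the set of fine vertices which satisfy this bound. If $\eta$ is small, then $G$ has the required size for all $f$, with probability at least $1-\eps$.

\emph{Chaining.} Let $y$ be fine. By (ii) and the description of the local algorithm, the boundaries of $H_i$ and $H_{i+1}$ have a set $A$ of at least $\min(k_i,k_{i+1})$ sides in common. On both boundaries, $\mathsf u_A$ has density at most $2/\eta_{k_i}\le2/\eta_{k_{i+1}}^2$. For $j\in\{i,i+1\}$, it follows that
\[ |f(A)-f(\partial H_j)|\le2\eta_{k_j}^{-2}\sqrt{\Xi_1(H_j)\,\En_{H_j}(f)} . \]
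By (iii), (iv) and \eqref{eq_doubling}, the holes at a dyadic scale $k\le l$ contribute in total at most
\[ C\eta_k^{-10}(k/l)^{(\beta-5/9)/2}\sqrt{R_lf^*(y)}\le C(\eta)\,(k/l)^{1/3}\sqrt{R_lf^*(y)} . \]
The scales between $l$ and $l/\eta$ contribute at most $C(\eta)\sqrt{R_lf^*(y)}$. For the last hole $H$, we simply write
\[ |f(y)-f(\partial H)|^2\le|V(H)|\,\En_H(f)\le C(\eta)\,l^{-1}f^*(y), \]
which is $o(R_l)f^*(y)$ since $R_l\ge c\,l^{-5/9}$. Summing these bounds proves the first item.

If we only sum from $H^*$ on, we get $|f(y)-f(\partial H^*)|\le C(\eta)\,\delta^{1/3}\sqrt{R_lf^*(y)}$ for $l$ large. By (v), two fine vertices at distance at most $\rho\sqrt l$ have the same hole $H^*$. The second item follows by taking $\delta$ small.
\end{proof}

\begin{corollary}\label{cor_reg}
For every $\eps>0$, there is a tight sequence of random variables $K_n$ with the following property. For every function $f$ on $M_n$, there is a set $G$ with $\mu_n(G)\ge1-\eps$ such that, for $y,y'\in G$, the quantity $|f(y)-f(y')|^2$ is at most $K_n\En_n(f)$, and is at most $\eps\En_n(f)$ if $d_n(y,y')\le1/K_n$.
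\end{corollary}

\begin{proof}
If $\lambda$ is large, then with probability close to $1$ the map $M_n$ has at most $\lambda n$ edges, and a largest face has half-degree $l\in[\ell/\lambda,\lambda\ell]$. Reroot $M_n$ at a uniform side of this face. On this event, and for each value of $l$, the law of the resulting disk is bounded by
\[ \frac{\lambda n}{l}\cdot\frac{q_lW^{(l)}}{w(n\le|V|\le2n)}\;\P_l\le C(\lambda)\,\ell^{\beta-1-2a+\beta+1}\,\P_l=\frac{C(\lambda)}{\ell}\,\P_l . \]
We sum over $l$, and apply Proposition \ref{prop_reg} with a parameter much smaller than $\eps$ and $1/C(\lambda)$.
\end{proof}

In Section \ref{sec_wall}, we will also need to know that a function which is small in volume is small on the boundary.

\begin{lemma}\label{lem_trace}
For every $\eps>0$, there is $K$ such that, for $l$ large enough and with $\P_l$-probability at least $1-\eps$, every $f:V(D_l)\to[0,1]$ satisfies
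\[ f(\partial D_l)\le\eps+\eps\sqrt{R_l\,\En(f)}+Kl^{-\beta}\sum_yf(y). \]
\end{lemma}

\begin{proof}
By Proposition \ref{prop_reg} and Lemma \ref{lem_vol}, there is $K_0$ such that a Boltzmann disk $H$ with large half-perimeter $k$ satisfies, with probability at least $1/2$,
\begin{equation}\label{eq_goodhole}
f(\partial H)\le\sqrt{K_0R_k\,\En_H(f)}+K_0k^{-\beta}\sum_{y\in H}f(y)\qquad\text{for all }f\ge0 .
\end{equation}
We will find many such disks along the boundary, in the same way as the blocks of \cite{BL}.

Let $\delta$ be small and $r=\delta l$. Place arcs of length $r$ around the boundary with spacing $\delta^{0.99}l$. For each such arc $A$ in turn, run the local algorithm at scale $r$, anchored at the rightmost side of $A$. We skip $A$ if a side within distance $10r$ of it has already been consumed. The trial \emph{succeeds} if its last step glues the peeled side at distance between $r$ and $2r$ on the left of $A$, and if the swallowed hole $H$ satisfies \eqref{eq_goodhole}. In that case $A\subset\partial H$ and $|\partial H|\le8r$, so $f(A)\le8f(\partial H)$.

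Under $\P_\infty$, each trial that we perform succeeds with conditional probability at least $c$. By \eqref{eq_reach}, the sum of the reaches is at most $\delta^{0.005}l$ with probability tending to $1$ as $\delta\to0$. On this event, a proportion at most $C\delta^{0.005}$ of the trials is skipped. Cut the boundary into \emph{slots} of length $\delta^{0.98}l$. With probability tending to $1$, all but a proportion $\eps$ of the slots contain a successful arc. By \eqref{eq_density}, the same is true under $\P_l$.

Choose one successful arc in each of these slots, and move all the $\mathsf u_{\partial D_l}$-mass of the slot uniformly onto it. The difference $\sigma$ between the two measures has density at most $\delta^{-0.02}$, and gives mass at most $\delta^{0.98}$ to any arc. Hence $\sigma(f)^2\le\delta^{-0.04}\,\Xi_\delta\,\En(f)$. By Lemma \ref{lem_flow}, this is at most $\delta^{1/4}R_l\En(f)$ with high probability. Finally, the chosen holes are disjoint. By \eqref{eq_goodhole} and the Cauchy--Schwarz inequality, the integral of $f$ against the moved mass is at most
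\[ C\sqrt{\delta^{0.98}R_r\,\En(f)}+Cr^{-\beta}\sum_yf(y). \]
Since $R_r\le C\delta^{-5/9}R_l$, the lemma follows for $\delta$ small.
\end{proof}

\section{Cutoff functions}\label{sec_cut}

In this section, we transfer Theorem \ref{thm_rsw} from boundary arcs to arbitrary subsets of $M_n$.

\begin{proposition}\label{prop_cut}
For every $\eps>0$, the following variables are tight:
\[ \max_{U,U':\ d_n(U,U')\ge\eps}\ \min\bigl\{\En_n(f):\ f=0\text{ on }U,\ f=1\text{ on }U'\bigr\}. \]
\end{proposition}

We first treat sets which can be explored in a Markovian way. Let $x_0,x_1,x_2,\dots$ be independent uniform vertices of $M_n$. A \emph{pattern} consists of a rational $r>0$ and of two disjoint, finite, nonempty sets $S,S'\subset\{1,2,\dots\}$. Let $A$ be the union of the open $d_n$-balls of radius $r$ around the $x_i$ with $i\in S$, and define $B$ in the same way from $S'$. The pattern is \emph{admissible} if $A$ and $B$ are connected, are incident to a common face, and satisfy $d_n(A,B)\ge r$.

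Let $\mathfrak e$ be obtained by gluing the faces incident to $A\cup B$ along the edges with an endpoint in $A\cup B$. If the pattern is admissible, then $\mathfrak e$ is connected, so it is a submap whose holes are filled by disks. The next lemma says that these disks are typical.

\begin{lemma}\label{lem_typical}
Fix a pattern and $\delta,\eps>0$. There are $\lambda,\eps'>0$ such that the following holds for $n$ large enough. Suppose that some holes of $\mathfrak e$ are declared \emph{bad}, possibly using additional randomness. Suppose also that, whatever lies outside it, a hole of perimeter in $[\delta\ell,\lambda\ell]$ filled with a Boltzmann disk is bad with probability at most $\eps'$. Then the probability that $\mathfrak e$ is connected, and has a hole of perimeter at least $\delta\ell$ which is bad or has perimeter more than $\lambda\ell$, is at most $\eps$. If the rule depends on $x_0$, the same is true on the event $x_0\in A$.
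\end{lemma}

\begin{proof}
Let $k$ be the number of marked vertices involved, and fix $i\in S$. Consider marked maps rooted at an edge leaving $x_i$, with the measure
\[ \mathbb W=n^{2-k+1/\beta}\,w/\deg(x_i). \]
Reroot $M_n$ uniformly at $x_i$. On the event $\{|E|\le Kn\}$, its law is at most $CK\,\mathbb W$. Moreover, $\mathbb W(\eta n\le|V|\le\lambda n)\le C(\eta)\lambda^k$ for $\lambda\ge1$.

The balls of radius $r$, and hence $\mathfrak e$, are unchanged if we change the maps filling the holes. Therefore, under $\mathbb W$ and given everything outside it, a hole is filled with a Boltzmann disk.

For $\lambda\ge\delta$, let $\omega(\lambda)$ be the $\mathbb W$-mass of the maps with a distinguished hole of perimeter in $[\lambda\ell,2\lambda\ell)$ and at most $2n$ vertices outside this hole. By Lemma \ref{lem_vol}, with probability at least $1/2$ the hole has between $c\lambda^\beta n$ and $C\lambda^\beta n$ vertices. The map then has at most $C(1+\lambda)^2n$ vertices, and at most $C(\delta)$ holes of that size. Hence $\omega(\lambda)\le C(\delta,k)(1+\lambda)^{2k}$. By Lemma \ref{lem_vol} again, the part of $\omega(\lambda)$ for which $|V|\le2n$ is at most $Ce^{-c\lambda}\omega(\lambda)$. In the range of the assumption, the part for which the hole is bad is at most $\eps'\omega(\lambda)$. It remains to sum over $\lambda=2^j\delta$, using the first bound for large $j$ and the second one for the others.
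\end{proof}

A corner of a hole is an \emph{$A$-junction} if it is joined to $A$ by an edge glued in $\mathfrak e$, and we define \emph{$B$-junctions} similarly. A hole is \emph{mixed} if it has junctions of both types. The sides between two consecutive junctions all belong to one face. If the pattern is admissible and these two junctions have different types, then the distance to one of the $x_i$ varies by at least $r/2$ between them. By Lemma \ref{lem_faces}, if $\delta$ is small, then outside an event of small probability, admissibility implies that
\begin{equation}\label{eq_sep}
\text{in every hole, junctions of different types are separated by at least $\delta\ell$ sides.}
\end{equation}
In that case, there are at most $(\delta\ell)^{-2}\sum_f\deg(f)^2$ mixed holes, and this bound is tight.

\begin{lemma}\label{lem_pattern}
For each pattern, the variable equal to $R_\ell\,\Ceff(A\lr B)$ if the pattern is admissible, and to $0$ otherwise, is tight.
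\end{lemma}

\begin{proof}
Cut the boundary of each hole into arcs of length about $\delta\ell/4$. Declare the hole bad if, inside it, the conductance between two non-adjacent arcs exceeds $K/R_\ell$. By Theorem \ref{thm_rsw} and \eqref{eq_doubling}, Lemma \ref{lem_typical} applies when $K$ is large.

Effective conductance is subadditive in each of its two sets. So under \eqref{eq_sep}, each mixed hole of perimeter at most $\lambda\ell$ which is not bad carries a function equal to $0$ at the $A$-junctions and to $1$ at the $B$-junctions, with energy at most $C(\lambda/\delta)^2K/R_\ell$. We extend these functions by $0$ on $A$, by $1$ on $B$, and by the appropriate constant on each other hole. This adds no energy.
\end{proof}

The topology of the carpet ensures that there are enough admissible patterns. From any subsequence we can extract another one, and use Skorokhod's representation theorem, so that the spaces, the points $x_i$ and the boundary of a largest face converge almost surely. Countably many further tight variables may be included in this convergence.

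\begin{lemma}\label{lem_topo}
In such a coupling, almost surely, for all distinct $z,z'\in\mathcal S$, there is a pattern which is admissible for all large $n$, and for which $A$ and $B$ contain all the vertices in fixed neighbourhoods of $z$ and $z'$ respectively.
\end{lemma}

\begin{proof}
By Lemma \ref{lem_faces}, the limit $F$ of the boundary of the face has at least two points. The Sierpi\'nski carpet is a locally connected continuum without cut points, so there are two disjoint paths in $\mathcal S$ joining $z$ and $z'$ to $F$. Choose $r$ such that they are at distance more than $10r$. The limits of the $x_i$ are dense. We can thus find along each path a chain of them, with consecutive points at distance less than $r/2$, whose ends are within $r/2$ of the ends of the path. These two chains define $S$ and $S'$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_cut}]
Take a coupling as above in which the variables of Lemma \ref{lem_pattern} also converge. By Lemma \ref{lem_topo} and compactness, there are finitely many patterns such that, for $n$ large, they are admissible and the sets $A_j\times B_j$ cover all the pairs of vertices at distance at least $\eps$. Let $f_j$ be the harmonic function equal to $0$ on $A_j$ and to $1$ on $B_j$. Given $U$ and $U'$, the function
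\[ f=\min_{x\in U}\ \max_{j:\ x\in A_j}f_j \]
equals $0$ on $U$ and $1$ on $U'$, and $\En_n(f)\le\sum_j\En_n(f_j)$. So the variables of the proposition are a.s. bounded along the subsequence, which proves tightness.
\end{proof}

\section{There are no thin wires}\label{sec_wall}

If the walk could cover a macroscopic distance in no time, there would be a function of bounded energy which vanishes along its path and is close to $1$ almost everywhere. We now show that there is no such function.

\begin{proposition}\label{prop_wall}
Fix a pattern and $K,\eps>0$. There is $\kappa>0$ such that, for $n$ large enough, the following event has probability at most $\eps$. The pattern is admissible, $x_0\in A$, and there is a function $v:V(M_n)\to[0,1]$, with $\En_n(v)\le K$ and $\mu_n(1-v)\le\kappa$, which vanishes at all the vertices outside $A$ visited by a random walk from $x_0$ before it hits $B$.
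\end{proposition}

This is a consequence of a statement about arbitrary explorations of a disk.

\begin{lemma}\label{lem_wall}
For all $\delta_0,K,\eps>0$, there is $\kappa>0$ such that the following holds for $l$ large enough, for any exploration of $D_l$ and any stopping time $\tau$. With probability at least $1-\eps$, if at least $\delta_0l$ sides of $\partial D_l$ are consumed at time $\tau$, then there is no $v:V(D_l)\to[0,1]$ such that
\[ R_l\,\En(v)\le K,\qquad\sum_y(1-v(y))\le\kappa l^\beta, \]
and $v$ vanishes at an endpoint of every edge peeled up to time $\tau$.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop_wall} using Lemma \ref{lem_wall}]
The walk drives an exploration of each hole of $\mathfrak e$, given everything outside this hole. Whenever the walk arrives at a vertex of the frontier, we peel the side on the right of this vertex until the vertex leaves the frontier. All its edges are then known, so the walk can make its next move. We stop once this has been done for a neighbour of $B$. Each peeled edge has a visited endpoint outside $A$.

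Consider the hole containing the first neighbour of $B$ visited by the walk. Up to that time, the walk has entered this hole only through $A$-junctions. So, by induction on the steps, each maximal arc of consumed original sides touches an $A$-junction. At the end, one of these arcs also touches a $B$-junction. Under \eqref{eq_sep}, at least $\delta\ell$ original sides have thus been consumed. We conclude by Lemma \ref{lem_typical}, where a hole is bad if the conclusion of Lemma \ref{lem_wall} fails for it. The parameters are adjusted by constant factors, since the perimeter lies in $[\delta\ell,\lambda\ell]$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem_wall}]
We will find at least $1/\delta$ arcs of length about $r=\delta l$, a positive proportion of which force $v$ to have some energy in small holes. Let $c_1=\min(\delta_0/2,1/20)$ and $c_2=c_1/1000$. Below, constants may depend on $c_1$. We call a swallowed hole \emph{small} if its perimeter is at most $2\delta^{0.9}l$.

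\emph{Choice of the arcs.} Let $\delta_1$ be small and $j_1=\delta_1^{2\alpha}l^\alpha$. We continue the exploration arbitrarily after $\tau$. By \eqref{eq_density} and \eqref{eq_exit}, we have $|X|\le\delta_1l$ up to time $j_1$, except with probability $C\delta_1^\alpha$. We discard this event. In each of the two cases below, we define $\delta$ and a family of $N\ge1/\delta$ disjoint arcs, with between $r$ and $2r$ sides, such that
\begin{equation}\label{eq_family}
\begin{gathered}
\text{at time $\tau\wedge j_1$, at least $c_1Nr$ of their sides lie on peeled edges}\\
\text{or on the boundaries of small holes.}
\end{gathered}
\end{equation}
\begin{itemize}
\item If $\tau\le j_1$, we take $\delta=\delta_1$ and we cut $\partial D_l$ into arcs. All the swallowed holes are small, so \eqref{eq_family} holds as soon as $\delta_0l$ sides are consumed.
\item If $\tau>j_1$, we take $\delta$ much smaller than $\delta_1$. For each of the first $j_1$ steps with increment at least $r$, we cut the sides that the new face adds to the frontier into arcs. Let $\Sigma^+$ be the number of these sides, and let $\Sigma^-$ be the total perimeter of the swallowed holes that are not small. Under $\P_\infty$, the increments divided by $l$ converge to a Poisson point process with intensity $\delta_1^{2\alpha}c_\pm|x|^{-a}dx$. So when $l\to\infty$ and then $\delta\to0$, the law of large numbers gives, in probability,
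\[ \frac{\Sigma^+}{l}\sim2\delta_1^{2\alpha}c_+\int_\delta^1x^{1-a}dx,\qquad
\frac{\Sigma^-}{l}\sim2\delta_1^{2\alpha}c_-\int_{\delta^{0.9}}^1x^{1-a}dx . \]
By \eqref{eq_density}, this also holds under $\P_l$. Thus $\Sigma^+/l\to\infty$, and $\Sigma^-/\Sigma^+$ tends to $0$ if $a>2$ and to $0.9$ if $a=2$. Since at most $3l$ sides remain on the frontier, \eqref{eq_family} holds with high probability.
\end{itemize}

\emph{The arcs are typical.} Each arc $A$ is created at a stopping time. At that time, it lies on the boundary of the current hole $H_A$, which is a Boltzmann disk with half-perimeter in $[l/2,2l]$. We call $A$ \emph{regular} if $\Xi^A(H_A)\le\delta^{-0.7}R_l$. In that case, every function $f$ on $H_A$ satisfies
\begin{equation}\label{eq_regular}
\Bigl(\frac1{|A|}\sum_{s\in A}|f(s)-f(\partial H_A)|\Bigr)^2\le\delta^{-0.7}R_l\,\En_{H_A}(f).
\end{equation}
By Lemma \ref{lem_flow}, an arc is irregular with conditional probability at most $C\delta^{0.13}$. In both families, the number of arcs is with high probability comparable to its expectation. So with high probability, at most $c_1N/16$ arcs are irregular.

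The two possible values of $\delta$ being fixed, the expected number of arcs is bounded. By Lemma \ref{lem_trace} applied to $1-v$, we can then choose $\kappa$ so small that, with high probability, any $v$ as in the statement satisfies
\begin{equation}\label{eq_traceA}
\sum_{s\in\partial H_A}(1-v(s))\le c_2r\qquad\text{for every arc }A .
\end{equation}
A side lying on a peeled edge has $v(s)\le1/2$. Hence each $\partial H_A$ contains at most $2c_2r$ such sides. The rest of the proof is deterministic.

\emph{Assigning holes to arcs.} Link an arc and a small hole if they have a side in common. This defines a simple bipartite planar graph. By Euler's formula, at most $6N$ of its links involve a hole of degree at least $3$. Among those, delete the links which account for fewer than $c_2r$ sides. Each small hole is now linked to at most $C\delta^{-0.1}$ arcs. By \eqref{eq_family}, the remaining links account for at least $(c_1-8c_2)Nr\ge c_1Nr/2$ sides. Consequently, there are at least $c_1N/16$ regular arcs which each share at least $c_1r/4$ sides with the holes linked to them.

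\emph{The energy near an arc.} Let $A$ be such an arc. Among the holes linked to $A$, we can choose either a single one that shares at least $c_1r/8$ sides with $A$, or several that together share between $c_1r/8$ and $c_1r/4$ sides with $A$. Let $f$ be equal to $v$ on the chosen holes and to $0$ elsewhere. An edge between two different holes is peeled, so $v$ vanishes at one of its endpoints. Therefore, $\En_{H_A}(f)$ is at most the energy of $v$ on the edges touching the chosen holes.

If $f(\partial H_A)\le1/2$, then by \eqref{eq_traceA} the shared sides contribute at least $c_1r/16-c_2r$ to the sum in \eqref{eq_regular}. If a single hole was chosen, we are in this situation, since $f(\partial H_A)\le C\delta^{0.9}$. If $f(\partial H_A)>1/2$, then several holes were chosen, so $f$ vanishes on at least $r/2$ sides of $A$, and the sum is at least $r/4$. In all cases, $R_l\,\En_{H_A}(f)\ge c\,\delta^{0.7}$.

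We finally sum over the arcs. Each edge is counted at most $C\delta^{-0.1}$ times, so
\[ K\ge R_l\,\En(v)\ge c\,N\,\delta^{0.7}\,\delta^{0.1}\ge c\,\delta^{-0.2}. \]
This is impossible if $\delta_1$ was chosen small enough.
\end{proof}

\section{Proof of Theorem \ref{thm_main}}\label{sec_proof}

By \cite{CMR}, we may view the spaces $V(M_n)$ as a converging sequence of compact subsets of a fixed separable Banach space. The theorem is then the combination of Lemmas \ref{lem_tight} and \ref{lem_markov} below. Indeed, tightness of the annealed laws of $Z^n$ implies tightness of the random laws $\mathbf P_n$. Stationarity and reversibility pass to the limit.

\begin{lemma}\label{lem_tight}
The processes $Z^n$ are tight, and their subsequential limits have continuous paths.
\end{lemma}

\begin{lemma}\label{lem_markov}
Almost surely, any subsequential limit $\mathbf P$ is the law of a mixing Markov process.
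\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem_tight}]
For a stationary reversible chain, the expected number of crossings from $U$ to $U'$ completed per unit time equals the minimal energy of a function equal to $0$ on $U$ and to $1$ on $U'$. Cover $M_n$ by a tight number of balls of radius $\eps/4$, and apply Proposition \ref{prop_cut}. We obtain tight variables $K_n(\eps)$ such that
\begin{equation}\label{eq_cross}
\mathbf E_n[N_\eps(t)]\le K_n(\eps)\,t ,
\end{equation}
where $N_\eps(t)$ is the largest number of disjoint subintervals of $[0,t]$ over which $Z^n$ moves by at least $\eps$.

This bounds the number of macroscopic moves, but not their speed. Suppose that the lemma fails. By stationarity, along a subsequence and with probability bounded from below, $Z^n$ moves by a fixed distance over a subinterval of $[1,2]$ whose length tends to $0$.

\emph{Locating a jump.} By \eqref{eq_cross} and the criterion of Aizenman and Burchard \cite{AB}, the interpolated curves $(t,Z^n_t)_{t\le3}$ are tight modulo reparametrization. We include them in the coupling of Lemma \ref{lem_topo}. With positive probability, the limiting curve has a maximal piece on which time is equal to a constant $t_0\ge1$, while the position is not constant.

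Let $z$ be the starting point of this piece. Choose a rational $\eps>0$ such that the piece reaches distance $8\eps$ from $z$, and let $z'$ be its first point at distance $2\eps$ from $z$. Take the pattern given by Lemma \ref{lem_topo} for $z$ and $z'$. Finally, choose a rational $s<t_0$ such that, from time $s$ until the piece begins, the curve stays within $\eps/2$ of $z$ and well inside the neighbourhood of $z$ provided by that lemma.

There are countably many choices for $\eps$, $s$ and the pattern, so one of them works with positive probability. We fix it, shift time by $s$, and call $x_0$ the new starting point, which is a uniform vertex. Let $\tau_A$ be the exit time from $A$, let $\tau_B$ be the hitting time of $B$, and let $\tau$ be the exit time from the ball of radius $6\eps$ around $x_0$. We have found $b>0$ and a sequence $t_n\to0$ such that, for $n$ large, the following event has probability at least $b$:
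\begin{itemize}
\item the pattern is admissible and $x_0\in A$;
\item the walk stays within $3\eps$ of $x_0$ until time $\tau_B$;
\item $\tau\le\tau_A+t_n$.
\end{itemize}

\emph{Building a forbidden function.} Let $u(x)$ be the expectation of $e^{-\tau/t_n}$ for the walk started from $x$. By the strong Markov property, the probability that the walk visits $\{u<b/10\}$ during $[\tau_A,\tau]$ and that $\tau\le\tau_A+t_n$ is at most $eb/10$. So with probability at least $b/2$, the event above holds and $u\ge b/10$ along the path between times $\tau_A$ and $\tau_B$.

By Proposition \ref{prop_cut}, there is a function $\chi$ with values in $[0,1]$ and tight energy $\En_n(\chi)$, equal to $1$ within distance $3\eps$ of $x_0$ and to $0$ beyond distance $4\eps$. The function $u$ is subharmonic on the support of $\chi$, and $0\le u\le1$. Hence
\[ \En(\chi u)=\En(u,\chi^2u)+\sum_{xy}u(x)u(y)\bigl(\chi(x)-\chi(y)\bigr)^2\le\En(\chi). \]
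Moreover, \eqref{eq_cross} gives $\mu_n(\chi u)\le K_n(\eps)\sqrt{t_n}+e^{-1/\sqrt{t_n}}$, which tends to $0$ in probability.

The function $v=\max(0,1-10\chi u/b)$ therefore has tight energy and satisfies $\mu_n(1-v)\to0$. With probability at least $b/2$, it vanishes at all the vertices outside $A$ visited before $\tau_B$. This contradicts Proposition \ref{prop_wall}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem_markov}]
We work in a coupling where $\mu_n$, $\mathbf P_n$ and the variables of Corollary \ref{cor_reg}, for all rational $\eps$, converge almost surely. We fix a realization.

Let $f_n$ be functions with $|f_n|\le1$ and $\sup_n\En_n(f_n)<\infty$. Take $G$ and $K_n$ from Corollary \ref{cor_reg}. The function
\[ x\mapsto1\wedge\min_{y\in G}\bigl(f_n(y)+2K_n\,d(x,y)\bigr) \]
is $2K_n$-Lipschitz on the ambient space, and is within $O(\sqrt\eps)$ of $f_n$ in $L^1(\mu_n)$. By the Arzel\`a--Ascoli theorem and a diagonal extraction, there are bounded continuous functions $g_j$ such that $\limsup_n\mu_n(|f_n-g_j|)\le2^{-j}$ along a subsequence. They converge in $L^1(\mu)$ to some $f$. By stationarity, for every $s\ge0$ and every bounded continuous functional $\Phi$ of the path, we have along this subsequence
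\begin{equation}\label{eq_strong}
\mathbf E_n\bigl[\Phi\,f_n(Z_s)\bigr]\longrightarrow\mathbf E\bigl[\Phi\,f(Z_s)\bigr].
\end{equation}

Let $P^n_t$ be the semigroup of $Z^n$. By the spectral theorem, $\En_n(P^n_tg)\le1/t$ whenever $|g|\le1$. Given continuous functions $|\varphi_i|\le1$ and times $0<t_1<\dots<t_k$, we can thus apply \eqref{eq_strong} to
\[ f_n(x)=\mathbf E_n\Bigl[\prod_i\varphi_i(Z_{t_i})\ \Big|\ Z_0=x\Bigr]. \]
If $\Phi$ depends only on the path up to time $s$, the Markov property of $Z^n$ gives in the limit
\[ \mathbf E\Bigl[\Phi\prod_i\varphi_i(Z_{s+t_i})\Bigr]=\mathbf E\bigl[\Phi\,f(Z_s)\bigr], \]
where $f$ depends neither on $\Phi$ nor on $s$. This is the Markov property of $Z$.

Finally, let $|g|\le1$ be continuous. By reversibility and the first bound of Corollary \ref{cor_reg},
\[ \mathbf E_n\bigl[g(Z_0)g(Z_{2t})\bigr]-\mu_n(g)^2=\operatorname{Var}_{\mu_n}(P^n_tg)\le4\eps+K_n/t . \]
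We let $n\to\infty$, then $t\to\infty$, and then $\eps\to0$. This shows that the semigroup of $Z$ satisfies $P_tg\to\mu(g)$ in $L^2(\mu)$. Mixing follows by density.
\end{proof}

\section{Perspectives}\label{sec_persp}

The main question left open is uniqueness. We expect that $\mathbf P$ is a measurable function of the stable carpet and that, up to a linear time change, it depends neither on the subsequence nor on $\mathbf q$ once $a$ is fixed. A related problem is to prove that $R_l=l^{\zeta+o(1)}$ for some exponent $\zeta=\zeta(a)$. By Theorem \ref{thm_main}, the time needed to cross $M_n$ would then be its diameter to the power $2a-1+2\zeta+o(1)$. This would be a finite-volume answer to the question of the true displacement exponent raised in \cite{CM}.

Our walk starts from a typical vertex. Controlling all the starting points at once, or the spectral gap, seems to require higher moments than those of Lemma \ref{lem_flow}. We also let the number of vertices vary between $n$ and $2n$, so that the holes can be compared with unconditioned Boltzmann disks. Fixing it exactly would require local limit estimates in Corollary \ref{cor_reg} and Lemma \ref{lem_typical}, which we have not carried out.

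Finally, Section \ref{sec_rsw} uses little more than the spatial Markov property, the tail of the negative jumps and the rarity of pinch points. It may therefore apply to other Markovian models of maps which are not self-dual, such as those decorated with an $O(n)$ loop model.

\end{document}
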